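\documentclass{amsart}
\usepackage{amssymb}
\newcommand\Real{\mathbb{R}}
\newcommand\sphere{\mathbb{S}}
\newcommand\pa{\partial}
\newcommand\ep{\epsilon}
\newcommand\im{\operatorname{Im}}
\newcommand\re{\operatorname{Re}}
\newcommand\WF{\operatorname{WF}}
\newcommand\supp{\operatorname{supp}}
\newcommand\Ran{\operatorname{Ran}}
\newcommand\dv{\operatorname{div}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cO{\mathcal{O}}
\newcommand\cP{\mathcal{P}}
\newcommand\cU{\mathcal{U}}
\newcommand\jp[1]{\langle #1\rangle}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\newtheorem{cor}[lemma]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{Def}[lemma]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}
\renewcommand{\theenumi}{\roman{enumi}}
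\renewcommand{\labelenumi}{(\theenumi)}

\begin{document}
\title[Wannier's threshold law]{Propagation of singularities at the break-up
threshold and Wannier's law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Wannier's threshold law for the Schr\"odinger operator of two
electrons in the Coulomb field of a fixed nucleus of any charge $Z\geq1$. The
rate at which a localized source sends both electrons to infinity with total
energy $\lambda$ is $(c+o(1))\lambda^\zeta$ as $\lambda\downarrow0$, where
$\zeta=\frac14\big(\sqrt{(100Z-9)/(4Z-1)}-1\big)$. The coefficient $c$ is read
off from the outgoing resolvent at zero energy, and it is positive for all
sources outside a proper subspace. In the limit the electrons leave in opposite
directions and share the energy according to a law depending only on $Z$. The
proof rests on a propagation of singularities theorem that is uniform down to
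the threshold, and on the exact asymptotics at the radial set.
\end{abstract}

\maketitle

\section{Introduction}
This paper concerns the two-electron Hamiltonian
\begin{equation}\label{eq:H}
H=-\tfrac12\Delta+V,\qquad
V=-\frac Z{|x_1|}-\frac Z{|x_2|}+\frac1{|x_1-x_2|},\qquad Z\geq1,
\end{equation}
on $L^2(\Real^3\times\Real^3)$, at energies just above the threshold $0$ where
it first becomes possible for both electrons to leave. We locate the
singularities at infinity of $(H-\lambda-i0)^{-1}f$ uniformly as
$\lambda\downarrow0$, compute their strength, and deduce the threshold
behavior of three-body break-up.

At a fixed non-threshold energy, Vasy \cite{V} showed that the singularities of
generalized eigenfunctions of many-body Hamiltonians with smooth Coulomb-type
interactions travel along generalized broken bicharacteristics. His theorem
excludes thresholds, gives no information at the radial sets, and does not
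measure the size of the singularities. All three issues are decisive for
break-up at small energy. Moreover, the two-body bound states accumulate at
$0$, and they carry off all but a vanishing fraction of the outgoing flux.

In 1953 Wannier \cite{W} predicted the size of this fraction from classical
mechanics and an equidistribution hypothesis on the trajectories that leave the
nucleus. He found the exponent
\begin{equation}\label{eq:zeta}
\zeta=\frac14\Big(\sqrt{\frac{100Z-9}{4Z-1}}-1\Big),
\end{equation}
which is about $1.127$ for $Z=1$ and $1.056$ for helium. We derive his law from
the Schr\"odinger equation.

\begin{thm*}
Let $f$ be a localized state, as in Definition~\ref{def:adm}. The probability,
per unit of total energy $\lambda$, that both electrons escape under
$e^{-itH}f$ is
\[
(c(f)+o(1))\lambda^\zeta,\qquad\lambda\downarrow0.
\]
Here $c$ is a non-negative Hermitian form, which is non-zero in every sector of
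total angular momentum. If $c(f)>0$, the angle between the final velocities
tends to $\pi$ in probability, and the fraction of the energy carried by one
electron has a limit law depending only on $Z$.
\end{thm*}

The precise statement is Theorem~\ref{thm:main}. It applies to double
photoionization of a bound state and, by Corollary~\ref{cor:impact}, to each
partial wave in ionization by electron impact.

Formal WKB derivations of the law were given by Peterkop \cite{P} and Rau
\cite{R}, and it agrees with experiment \cite{CR,KSA}. It has also been
disputed: for $Z=1$ Temkin \cite{T} proposed a modulated multiple of
$\lambda/(\log\lambda)^2$. The theorem excludes such an asymptotic law for
every localized source, whether or not $c(f)$ vanishes. We know of no earlier
proof of Wannier's law, or of the upper bound $O(\lambda^\zeta)$.

On the mathematical side, asymptotic completeness for \eqref{eq:H} is due to
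Enss \cite{E}, and for any number of particles to Derezi\'nski \cite{D}. The
stationary theory away from thresholds has been developed by Skibsted
\cite{S2,S3}. Zero energy for two-body operators with slowly decaying
potentials is treated in \cite{Y,FS,DS}. Skibsted and Wang \cite{SW} analyze
two-cluster thresholds of many-body operators, a framework which does not
include the three-body threshold $0$.

Here is an outline of the proof. At distance $L$ from the origin the equation is
semiclassical, with $h=L^{-1/2}$ and energy $\lambda L$. Complex scaling
\cite{BC} gives resolvent estimates of the type in \cite{JMP}, and for Coulomb
forces these are uniform in $\lambda\geq0$; the positivity behind this is that
of the weakly conjugate operator method \cite{Ri}. We pass through binary
collisions by the Kustaanheimo--Stiefel map, following G\'erard and Knauf
\cite{GK}. It follows that the singularities lie on the classical trajectories
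ejected from triple collision. These are the trajectories Wannier considered.
They all issue from one radial set, of saddle type, and up to rotation they are
labelled by a real parameter $\beta$. Both electrons escape when
$|\beta|<\beta_0\lambda^\zeta$.

The main step is to prove that the quantum flux is asymptotically
equidistributed in $\beta$, which is what Wannier assumed. For this we adapt the
test modules that Hassell, Melrose and Vasy \cite{HMV} introduced at radial
points of order zero potentials; see also Herbst and Skibsted \cite{HS}.
Finally, positive commutator estimates show that the much larger flux on the
remaining trajectories contributes only $O(\lambda^\infty)$ to break-up.

Section~\ref{sec:results} contains the statements, and
Section~\ref{sec:bichar} describes the bicharacteristics. The resolvent is
estimated in Section~\ref{sec:res}, and its singularities are located in
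Section~\ref{sec:prop}. Section~\ref{sec:radial} treats the radial set,
Section~\ref{sec:channels} the outgoing channels, and Section~\ref{sec:law}
completes the proofs. The classical facts are proved in the appendix.

\section{Notation and detailed statement of results}\label{sec:results}
We write $x=(x_1,x_2)$, $r_j=|x_j|$, $r_{12}=|x_1-x_2|$ and $r=|x|$. The
collision planes are $\{x_1=0\}$, $\{x_2=0\}$ and $\{x_1=x_2\}$. Let
$A=\frac12(x\cdot D+D\cdot x)$, and let $J$ be the total angular momentum. Inner
products are antilinear in the first slot. We use the semiclassical calculus,
with elliptic regularity and real principal type propagation, as in
\cite[Appendix~E]{DZ}. In Section~\ref{sec:channels} we use its version with
symbol estimates in $x$ as well as in $p$, cf.\ \cite{M}.

We need the following facts from scattering theory \cite{E,D,DG}. There is a
vector $P^+=(P_1^+,P_2^+)$ of commuting self-adjoint operators, the asymptotic
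velocity, such that $e^{itH}F(x/t)e^{-itH}\to F(P^+)$ strongly as
$t\to+\infty$, for $F\in C_0(\Real^6)$. It commutes with $H$, and
$1_{\{0\}}(P^+)$ projects onto the bound states. The projection
$\Pi=1_{\{p_1\neq0,\,p_2\neq0\}}(P^+)$ has the same range as the Dollard wave
operator of the free channel. In particular,
\begin{equation}\label{eq:free}
\big(F(-\tfrac12\Delta)-F(H)\big)e^{-itH}\Pi\to0\quad\text{strongly, for }
F\in C_0(\Real).
\end{equation}

\begin{Def}\label{def:adm}
A function $f$ is \emph{admissible} if
\begin{enumerate}
\item it lies in a finite sum of eigenspaces of $J^2$;
\item $\jp x^mA^jf\in L^2$ for all $m$ and $j$;
\item it is smooth off the collision planes, and all its derivatives decay
rapidly at infinity in closed cones meeting these planes only at $0$.
\end{enumerate}
An \emph{admissible family} $f_\lambda$, $0\leq\lambda\leq1$, is one which is
continuous in the seminorms implicit in (ii) and (iii), with fixed eigenspaces
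in (i).
\end{Def}

For example, a polynomial times an eigenfunction of $H$ with an isolated
eigenvalue is admissible, by exponential decay and dilation analyticity. This
includes the dipole source of photoionization.

For $0\leq e_1<e_2\leq1$ and $0\leq\vartheta_0<\pi$ let
\begin{equation}\label{eq:O}
\cO=\{p:\ p_1\neq0,\ p_2\neq0,\ \ e_1\leq|p_1|^2/|p|^2\leq e_2,\ \
\angle(p_1,p_2)\geq\vartheta_0\}.
\end{equation}
The break-up rate into $\cO$ is
\begin{equation}\label{eq:sigma}
\sigma_{\cO}(\lambda;f)=\lim_{\delta\downarrow0}
\delta^{-1}\|1_{[\lambda,\lambda+\delta]}(H)\,1_{\cO}(P^+)f\|^2 .
\end{equation}
For given $f$ the limit exists for almost every $\lambda$. Our assertions about
it hold at every $\lambda$, for both the upper and the lower limit. The total
rate $\sigma(\lambda;f)$ corresponds to $e_1=\vartheta_0=0$ and $e_2=1$, that
is, to $1_\cO(P^+)=\Pi$.

\begin{thm}\label{thm:main}
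Let $Z\geq1$. There are a constant $c_Z>0$ and a probability measure $\mu_Z$ on
$[0,1]$, with full support and no atoms, such that the following hold.
\begin{enumerate}
\item For admissible $f$, the limit $u_0=(H-i0)^{-1}f$ exists in
$L^2_{\mathrm{loc}}$, and so does the finite limit
\[
c(f)=c_Z\lim_{s\to\infty}s^{\zeta+9/2}
\int_{\sphere^2\times\sphere^2}|u_0(s\omega_1,s\omega_2)|^2\,d\omega_1\,d\omega_2.
\]
\item For every admissible family and every $\cO$ as in \eqref{eq:O},
\[
\sigma_\cO(\lambda;f_\lambda)
=\big(c(f_0)\,\mu_Z([e_1,e_2])+o(1)\big)\lambda^\zeta,\qquad\lambda\downarrow0.
\]
\item For every integer $\ell\geq0$ there is $f\in C_c^\infty(\Real^6)$ with
$J^2f=\ell(\ell+1)f$ and $c(f)>0$.
\end{enumerate}
\end{thm}

\begin{rem}
By (i) and (iii), the zeros of $c$ form a proper subspace. Symmetry can force
$c(f)=0$. For instance, if $f$ is rotation invariant and odd under exchange,
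then $u_0$ vanishes at $r_1=r_2$. We do not decide whether $c(f)\neq0$ for a
particular physical source.
\end{rem}

In stationary terms, $2\pi\sigma(\lambda;f)$ is the flux of
$(H-\lambda-i0)^{-1}f$ in the free channel. We take this as the meaning of
break-up flux in the next statement. As in \cite{V}, the generalized
eigenfunction with prescribed incoming data is built from a parametrix.

\begin{cor}\label{cor:impact}
Let $Y$ be a finite sum of spherical harmonics, and let
$k_\lambda=(2\lambda+Z^2)^{1/2}$. There is a function $\tilde u_\lambda$, with an
expansion in powers of $r_2^{-1}$ whose leading term is the incoming wave
\[
r_2^{-1-i(Z-1)/k_\lambda}\,e^{-ik_\lambda r_2}\,Y(x_2/r_2)\,e^{-Zr_1},
\]
such that $f_\lambda=(H-\lambda)\tilde u_\lambda$ is an admissible family. The
generalized eigenfunction $\tilde u_\lambda-(H-\lambda-i0)^{-1}f_\lambda$ has
break-up flux $(2\pi c(f_0)+o(1))\lambda^\zeta$.
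\end{cor}

\section{Bicharacteristics}\label{sec:bichar}
Let $H_h=-\frac12h^2\Delta+V$. Near $\{x_1=0,\ x_2\neq0\}$ we substitute
$x_1=\mathcal K(q)$, where $\mathcal K:\Real^4\to\Real^3$ is the quadratic Hopf,
or Kustaanheimo--Stiefel, map. Thus $r_1=|q|^2$, the fibers are the orbits of a
circle action, and $\mathcal K_*dq$ is a multiple of $dx_1/r_1$. Rotations and
dilations lift to linear maps. On lifts of $H^2_{\mathrm{loc}}$ functions,
$r_1(H_h-E)$ acts as
\begin{equation}\label{eq:KS}
-\tfrac18h^2\Delta_q-Z+|q|^2\big(-\tfrac12h^2\Delta_{x_2}-Z/r_2+1/r_{12}-E\big),
\end{equation}
which has smooth coefficients; see \cite{GK,FHHS}. By Hardy's inequality,
lifting maps $H^2_{\mathrm{loc}}$ to $H^1_{\mathrm{loc}}$, and
$L^2_{\mathrm{loc}}$ to $H^{-1}_{\mathrm{loc}}$. We treat $x_2=0$ in the same
way.

A \emph{trajectory} is a solution of $\dot x=p$, $\dot p=-\nabla V$, continued
through these collisions by the null bicharacteristics of \eqref{eq:KS} on
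which the momentum of the circle action vanishes. The collisions are isolated,
since $|p_q|^2=8Z$ at $q=0$.

\begin{Def}
An \emph{ejection trajectory} is a maximal trajectory with energy $E\geq0$ and
zero total angular momentum on which $x\cdot p\geq0$. We denote by $\Gamma$ the
set of all $(E,x,p)$ on such trajectories, including the lifted collision
points.
\end{Def}

We use the variables
\[
R=\frac{r_1+r_2}{\sqrt2},\quad \xi=\frac{r_2-r_1}{\sqrt2},\quad
\alpha=\frac\xi R,\quad S=\log R,\quad\kappa=ER,
\]
and set $\nu_0=2^{1/4}(4Z-1)^{1/2}$. The \emph{radial set} consists of the zero
energy trajectories with $x_1=-x_2$, $p\parallel x$ and
$\dot R=\nu_0R^{-1/2}$. Let
$\cU=\{\kappa\leq\ep_0,\ |\alpha|\leq\ep_0\}$. The number $\ep_0>0$ depends only
on $Z$, and will be decreased finitely many times.

\begin{prop}\label{prop:cl}
\begin{enumerate}
\item Ejection trajectories are collinear, $x=(r_1\omega,-r_2\omega)$ with
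$\omega\in\sphere^2$ fixed. They start in $\cU$, and $r$ increases along them.
Over $\cU$ they are exactly the gradient lines of a solution
$\Phi_0(r_1,r_2)=R^{1/2}\varphi_0(\kappa,\alpha)$ of the collinear eikonal
equation, where $\varphi_0$ is smooth and even in $\alpha$.
\item Write $X_0=R^{3/2}\nabla\Phi_0=X_0^S\pa_S+X_0^\alpha\pa_\alpha$. At
$\kappa=\alpha=0$ we have $X_0^S=\nu_0$ and $X_0^\alpha/\alpha=\nu_0\zeta$. There
is a first integral $\beta=R^{-\zeta}\alpha\,d(\kappa,\alpha)$ of $X_0$, with $d$
smooth and $d(0,0)=1$. Ejection trajectories are thus labelled by
$(E,\beta,\omega)$, and for $E>0$ the scaling $x\mapsto Ex$ sends this label to
$(1,E^{-\zeta}\beta,\omega)$.
\item There is $\beta_0\in(0,\infty)$ with the following properties at $E=1$.
If $|\beta|<\beta_0$, then $\dot r_j\to v_j>0$, and $\beta\mapsto v_1^2/2$ is a
decreasing homeomorphism of $(-\beta_0,\beta_0)$ onto $(0,1)$. If
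$|\beta|>\beta_0$, one electron stays bounded and the speed of the other tends
to a limit greater than $\sqrt2$.
\item Along the radial set, the linearized equation for the deviation of
$\angle(x_1,x_2)$ from $\pi$ has the characteristic exponents
$-\frac14\pm\frac14\sqrt{(4Z-9)/(4Z-1)}$ with respect to $S$.
\end{enumerate}
\end{prop}

This is proved in the appendix. We call the trajectories in (iii)
\emph{escaping} and \emph{captured}, respectively. The measure $\mu_Z$ is the
image of normalized Lebesgue measure on $(-\beta_0,\beta_0)$ under
$\beta\mapsto v_1^2/2$.

\section{The resolvent}\label{sec:res}
Let $\Omega=\{z:\re z\geq0,\ \im z>0,\ |z|\leq1\}$ and
$G(z)=r^{-1}(H-z)^{-1}r^{-1}$.

\begin{lemma}\label{lem:res}
Let $B(z)$ be $G(z)$ or $z(H-z)^{-1}$. For $z\in\Omega$ and real $m,n$,
\begin{equation}\label{eq:res}
\|1(A\leq m)\,B(z)\,1(A\geq n)\|\leq
\begin{cases}C(1+m-n),&m\geq n,\\ Ce^{(m-n)/2},&m\leq n.\end{cases}
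\end{equation}
Between the weights $\jp A^{-2}$, the operator $G(z)$ extends weakly
continuously to $\overline\Omega$, and $(H-z)^{-1}$ to
$\overline\Omega\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $K_s=-\frac12e^{-s}\Delta+V-e^sz$. For real $s$ we have
$e^{isA}(H-z)^{-1}e^{-isA}=e^sK_s^{-1}$ and
$e^{isA}r^{-1}e^{-isA}=e^{-s}r^{-1}$. For $0\leq\im s\leq\frac12$, the numerical
range of $K_s$ has imaginary part at most $-\im(e^sz)<0$. Since $V$ is
infinitesimally $\Delta$-bounded, $K_s^{-1}:H^{-1}\to H^1$ is holomorphic there.
At $s=i\theta$,
\[
-\im\jp{v,K_{i\theta}v}\geq\sin\theta\,
\big(\tfrac12\|\nabla v\|^2+|z|\,\|v\|^2\big).
\]
By Hardy's inequality, the continuation $B_\theta$ of $e^{isA}Be^{-isA}$ to
$s=i\theta$ has norm at most $C/\theta$. For vectors with compact $A$-spectrum,
$\jp{g_1,Bg_2}=\jp{e^{\theta A}g_1,B_\theta e^{-\theta A}g_2}$. So the left side
of \eqref{eq:res} is at most $Ce^{\theta(m-n)}/\theta$, and we take
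$\theta=1/(2+m-n)$ or $\theta=\frac12$.

Dyadic summation shows that $\jp A^{-2}B\jp A^{-2}$ is uniformly bounded. It
therefore suffices to prove weak continuity of $B_\theta$ for one $\theta$. At
$z\neq0$ this is clear, since $K_{i\theta}$ remains invertible. As $z\to0$, the
functions $v_z=K_{i\theta}^{-1}r^{-1}g$ have $\nabla v_z$ and $v_z/r$ bounded in
$L^2$. The difference $v$ of two weak limit points solves
$(-\frac12e^{-i\theta}\Delta+V)v=0$. Pair this with $\chi_L^2v$, where
$\chi_L=\chi(x/L)$ is a cutoff, and take imaginary parts. We get
$\sin\theta\,\|\chi_L\nabla v\|\leq2\|v\nabla\chi_L\|\to0$, so $v=0$.
\end{proof}

Let $\cD$ be the space of $f$ for which the seminorms $\|\jp xf\|$ and
$\|A^j1(A<0)rf\|$, $j\geq0$, are finite. It contains the admissible functions.

\begin{cor}\label{cor:res}
\begin{enumerate}
\item For intervals $I\subset[\lambda/2,2\lambda]\subset(0,1)$,
\[
\|\jp x^{-1}1_I(H)\|_{L^2\to H^2}\leq C(|I|/\lambda)^{1/2}.
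\]
\item For $f\in\cD$, the function $u_z=(H-z)^{-1}f\in L^2_{\mathrm{loc}}$ extends
continuously to $z\in\overline\Omega$. The quantities
\[
\|\jp x^{-3}u_z\|_{H^2},\qquad\|\jp A^{-2}r^{-1}u_z\|,\qquad
\|A^j1(A<0)r^{-1}u_z\|
\]
are bounded by seminorms of $f$, uniformly in $z$.
\end{enumerate}
\end{cor}

\begin{proof}
Stone's formula and \eqref{eq:res} give
$\|1(|A|\leq m)1_I(H)\|^2\leq Cm|I|/\lambda$ for $m\geq1$. Hence
$\|\jp A^{-1}1_I(H)\|^2\leq C|I|/\lambda$. Now (i) follows from the boundedness
of $\jp x^{-1}(H+i)^{-1}\jp A$ and elliptic regularity.

For the last two bounds in (ii), write $r^{-1}u_z=G(z)rf$. Split $rf$ into
$1(A\geq0)rf$ and the pieces $1_{[n,n+1)}(A)rf$, $n<0$, and apply
\eqref{eq:res}. The second bound controls $\jp x^{-3}u_z$ in $H^{-2}$. Two
applications of $u_z=(H+i)^{-1}(f+(z+i)u_z)$ then give the first. Continuity
follows from these bounds, weak continuity and local compactness.
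\end{proof}

\section{Propagation of singularities}\label{sec:prop}
Let $v$ be a family of functions, bounded in a polynomially weighted $L^2$
space, which depends on $\lambda\in[0,1]$ and possibly on other parameters. For
$L\geq1$ put
\[
v^L(x)=v(Lx),\qquad h=L^{-1/2},\qquad E=\lambda L.
\]
Then $(H-\lambda)u=f$ becomes $(H_h-E)u^L=Lf^L$. For $x_0\neq0$ we say that
$(E_0,x_0,p_0)\notin\WF(v)$ if there is a semiclassical pseudodifferential
operator $Q$, elliptic at $(x_0,p_0)$, such that $Qv^L=O(h^\infty)$ in some
Sobolev space, uniformly for $E$ near $E_0$. The point $p_0$ may lie at fiber
infinity. Near $x_j=0$ the definition is applied to the lift of $v^L$. If $v^L$
is polynomially bounded in $H^s$, interpolation gives $Qv^L=O(h^\infty)$ in
$H^{s'}$ for all $s'<s$, when $Q$ has order $0$.

Let $\Gamma_\infty$ consist of the points at fiber infinity where $q=0$, $p_q=0$
and $p_2$ is a positive multiple of $x_2$, together with their images under
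exchange of the electrons. These points represent outgoing waves in which one
electron is tightly bound.

\begin{thm}\label{thm:prop}
Let $f$ range over a bounded subset of $\cD$, within a fixed finite sum of
eigenspaces of $J^2$. Suppose that $f$ decays rapidly in $L^2$, uniformly, in a
conic neighborhood of the collision planes, and that $\WF(f)\subset\Gamma$. Then
$u=(H-\lambda-i0)^{-1}f$ satisfies
\[
\WF(u)\subset\Gamma\cup\Gamma_\infty .
\]
Moreover, $u^L=O(h^\infty)$ in $H^1$ near each point with $x_1=x_2\neq0$, for
bounded $E$.
\end{thm}

\begin{proof}
By Corollary~\ref{cor:res}, $u^L$ is polynomially bounded in
$H^2_{\mathrm{loc}}$. Near $x_1=x_2$ we have $V-E\geq1$. Pairing the equation
with $\chi^2u^L$, for a cutoff $\chi$ supported there, gives
\[
\|h\nabla(\chi u^L)\|^2+\|\chi u^L\|^2\leq Ch^2\|u^L\nabla\chi\|^2+O(h^\infty).
\]
Iteration proves the last assertion.

Elsewhere the equation has smooth coefficients, after lifting by \eqref{eq:KS}.
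The function $u$ is annihilated by a fixed polynomial in $J^2$, and its lift is
invariant under the circle action. By elliptic regularity, $\WF(u)$ lies in the
characteristic set, and the total angular momentum and the momentum of the
circle action vanish on it.

Next, $x\cdot p\geq0$ on $\WF(u)$, also at fiber infinity. Indeed, for $\ep>0$
we have $1(A<-\ep/h)r^{-1}u=O(h^\infty)$ in $L^2$. Choose coordinates in which
dilations translate the first variable; these exist in the lifted space too. Up
to a smooth factor, the remaining part of $r^{-1}u$ has semiclassical Fourier
transform in that variable supported in $[-\ep,\infty)$. Its wave front set
therefore lies in the closure of $\{x\cdot p\geq-\ep\}$.

At fiber infinity the only characteristic points are those with $q=0$ and
$p_q=0$. There the conditions just found read $x_2\times p_2=0$ and
$x_2\cdot p_2\geq0$, which defines $\Gamma_\infty$. Finally, take a finite
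characteristic point, not in $\Gamma$, at which the conserved momenta vanish. Its
backward trajectory reaches $\{x\cdot p<0\}$ without meeting $\WF(f)$. By real
principal type propagation, the point is not in $\WF(u)$.
\end{proof}

\section{The radial set}\label{sec:radial}
We now work over $\cU\cap\{R\geq1\}$, in the unscaled variables, so
$\kappa=\lambda R$. Write $x_1=r_1ge_3$ and $x_2=-r_2g\vartheta$, with
$g\in SO(3)$ and $\vartheta\in\sphere^2$. In the variable $g$ our functions lie in
a fixed finite dimensional space, so we regard $r_1r_2u$ as a vector valued
function of $(r_1,r_2,\vartheta)$. Let $y\in\Real^2$ be rotationally symmetric,
area preserving coordinates for $\vartheta$, centered at $e_3$. The measure
becomes $R^2\,dS\,d\alpha\,dy$. Since the angular momentum of the first electron
is $J$ minus that of the second,
\[
H=-\tfrac12(\pa_{r_1}^2+\pa_{r_2}^2)-\tfrac12R^{-2}\mathsf g(\alpha)\Delta_\vartheta
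+V+r_1^{-2}\mathcal J,\qquad \mathsf g=R^2(r_1^{-2}+r_2^{-2}).
\]
Here $\mathcal J$ is a formally self-adjoint first order matrix operator in
$\vartheta$. Gradients below refer to the metric of the second order part.

Let $-\gamma$ be the larger real part of the exponents in
Proposition~\ref{prop:cl}(iv), and let $k$ be the least even integer with
$k\gamma\geq\frac12$. Thus $\gamma=\frac14$ and $k=2$ if $Z\leq\frac94$, while
$0<\gamma<\frac14$ if $Z>\frac94$. We choose a phase
\[
\Phi=\Phi_0+R^{1/2}\sum_{0<j<k,\ j\text{ even}}\varphi_j(\kappa,\alpha)|y|^j
\]
such that
\[
\tfrac12|\nabla\Phi|^2+V-\lambda=R^{-1}e(\kappa,\alpha,y),\qquad e=O(|y|^k).
\]
For $Z\leq\frac94$ this is just $\Phi_0$. Otherwise, the terms of order $|y|^2$
give a Riccati equation
\[
X_0\varphi_2+\tfrac12X_0^S\varphi_2+2\mathsf g\varphi_2^2+\mathsf w(\alpha)=0,
\qquad \mathsf g(0)=4,\quad\mathsf w(0)=\sqrt2/16 .
\]
At $\kappa=\alpha=0$ we take the root $2\mathsf g\varphi_2=-\nu_0\gamma$. The higher
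terms prescribe $(X_0+\frac12X_0^S+2j\mathsf g\varphi_2)\varphi_j$. Each equation
has the form $X_0\varphi_j=F_j(\kappa,\alpha,\varphi_j)$, with
$\pa F_j/\pa\varphi_j=-\nu_0(\frac12-j\gamma)<0$ at the relevant zero. Since $X_0$
has a source at $\kappa=\alpha=0$, the unstable manifold of this zero is the graph
of a smooth solution, even in $\alpha$.

Let $\chi_0(y)$ be a radial cutoff equal to $1$ near $0$, and put
\[
a=\chi_0R^{1/4}e^{-i\Phi}r_1r_2u,\qquad a_f=i\chi_0R^{7/4}e^{-i\Phi}r_1r_2f .
\]
The operator $\cP=iR^{7/4}e^{-i\Phi}(H-\lambda)e^{i\Phi}R^{-1/4}$ is formally
skew-adjoint for $dS\,d\alpha\,dy$, and
\begin{equation}\label{eq:P}
\cP=X+\tfrac12\dv X+iR^{1/2}e+i\mathsf m+iR^{-1/2}(Q_1+Q_2),\qquad
X=R^{3/2}\nabla\Phi .
\end{equation}
Here $\mathsf m$ is a Hermitian matrix, $Q_1$ is a scalar second order operator in
$(S,\alpha)$, and $Q_2$ is a formally self-adjoint second order operator in $y$
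with scalar principal part. All coefficients are smooth in $(\kappa,\alpha,y)$,
and those of $Q_1$ depend only on $\alpha$. The $S$ and $\alpha$ components of $X$
differ from those of $X_0$ by $O(|y|^2)$, and the $y$ components vanish at $y=0$.

We use two groups of test operators. Those of \emph{weight} $1$ are the
components of $R^\gamma y$ and $R^{\gamma-1/2}D_y$. Those of weight $k+1$ are
\[
\pa_S,\ \pa_\alpha\quad\text{if }Z\leq\tfrac94;\qquad
R^{-\gamma}\pa_S,\ R^{-\gamma}\pa_\alpha,\ R^{-\gamma}\pa_y\quad\text{if }Z>\tfrac94 .
\]
Put $\gamma'=0$ in the first case and $\gamma'=\gamma$ in the second. A \emph{word}
is a product of test operators, possibly empty; its weight is the sum of their
weights.

In this section $f$ satisfies the hypotheses of Theorem~\ref{thm:prop} and, with
uniform constants,
\begin{equation}\label{eq:source}
Wa_f\in L^2\ \text{for all words }W,\qquad
\int\eta\,dS\leq C,\quad\eta(S)=R^{\zeta/2}\sup_\alpha\|a_f\|_{L^2_y}.
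\end{equation}
Admissible families qualify. By interior elliptic regularity, all derivatives of
$a$ are polynomially bounded. By Theorem~\ref{thm:prop} and
Proposition~\ref{prop:cl}(i), on each dyadic range of $R$ the function $a$ is
microlocalized, modulo $O(R^{-\infty})$, to
\begin{equation}\label{eq:zero}
y=0,\qquad R^{-1/2}(D_S,D_\alpha,D_y)=0 .
\end{equation}
In particular $\cP a=a_f+O(R^{-\infty})$, with all derivatives.

\begin{prop}\label{prop:module}
Let $\ep>0$. If $\ep_0$ is small enough, there is $m_0$ such that for every word
$W$, of weight $n$, the function $R^{-m_0-\ep n}Wa$ is uniformly bounded in
$L^2(dS\,d\alpha\,dy)$.
\end{prop}

\begin{proof}
Let $\cA$ be the algebra generated by smooth matrix functions of
$(\kappa,\alpha,y)$, negative powers of $R$, and the derivatives $R^{-1/2}\pa$ in
$(S,\alpha,y)$. Let $\cA_0$ be the ideal generated by these derivatives, the
negative powers of $R$, and $\kappa,\alpha,y$. Commutation with a test operator
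preserves $\cA$. If $M$ is the column of the test operators of one weight, we
claim that
\begin{equation}\label{eq:comm}
[\cP,M]=(\mathsf C+\mathsf E)M+M' .
\end{equation}
Here $\mathsf C$ is a constant matrix with spectrum in $\{\re\leq0\}$, the entries
of $\mathsf E$ lie in $\cA_0$, and those of $M'$ are $\cA$-combinations of words of
lower weight.

Consider weight $1$. In the commutator with $R^{\gamma-1/2}D_y$, the $S$ and
$\alpha$ components of $X$ produce $O(y)R^{\gamma-1/2}\pa$, which belongs to
$\cA_0R^\gamma y+\cA$. The term $R^{1/2}e$ produces $R^\gamma\pa_ye$, a smooth
multiple of $R^\gamma y$. The other terms of \eqref{eq:P} have the required form
directly. The matrix $\mathsf C-\nu_0\gamma$ is the linearization of the Hamilton
vector field of $-i\cP$ in $(y,R^{-1/2}p_y)$. Its eigenvalues are $\nu_0$ times
the exponents in Proposition~\ref{prop:cl}(iv), so the claim follows from the
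definition of $\gamma$.

For weight $k+1$, the vector field $X$ gives a diagonal $\mathsf C$. Its entries
are $-\nu_0\gamma'$ for $\pa_S$, $-\nu_0(\gamma'+\zeta)$ for $\pa_\alpha$, and, when
$Z>\frac94$, $0$ for $\pa_y$. As $k\gamma\geq\frac12$, the term $R^{1/2}e$ gives
$\cA$-multiples of monomials of degree at most $k$ in $R^\gamma y$. The term $Q_1$
contributes to $\mathsf E$ and $M'$. So does $Q_2$ if $Z>\frac94$. If
$Z\leq\frac94$, it gives polynomials of degree $2$ in $R^{-1/4}D_y$, which have
lower weight. This proves \eqref{eq:comm}.

Put $\ep'=\nu_0\ep/8$, and change the basis of test operators so that
$\re\mathsf C\leq\ep'$. Choose $\ep_0$ so that, on \eqref{eq:zero} and over a
region somewhat larger than $\cU$, the principal symbol of $\mathsf E$ has norm
less than $\ep'$, while $X^S>\nu_0/2$ and $X^\alpha/\alpha>0$. We argue by
induction on $n$, proving the estimate on all intermediate regions. The case
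$n=0$ holds for some $m_0\geq1$.

Let $b$ be the column of all $Wa$ with $W$ of weight $n$. By \eqref{eq:comm},
\[
\cP b=\mathsf B b+b',
\]
where $\mathsf B$ has entries in $\cA$, and the real part of its principal symbol
is less than $2n\ep'$ on \eqref{eq:zero}. Elements of $\cA$ act boundedly on
functions microlocalized to \eqref{eq:zero}. Hence
$R^{-m_0-\ep n}b'\in L^2$, by the inductive hypothesis and \eqref{eq:source}.

Let $m\geq m_0+\ep n$ and
$w=R^{-m}\chi_1(\alpha)\chi_2(R/R_1)\chi_3(R)$. Here $\chi_1$ decreases in
$|\alpha|$ and is constant near $0$, $\chi_2$ decreases, and $\chi_3$ cuts off a
bounded range of $R$. We take $R_1$ proportional to $1/\lambda$, or arbitrarily
large if $\lambda=0$. By skew-adjointness,
\[
\jp{b,[w^2,\cP]b}=2\re\jp{w^2b,\mathsf Bb+b'} .
\]
On \eqref{eq:zero} the principal symbol of $[w^2,\cP]$ is $-X(w^2)$. In a fixed
neighborhood of \eqref{eq:zero}, differentiating $\chi_1$ or $\chi_2$ gives
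non-negative terms, and differentiating $R^{-2m}$ gives at least $m\nu_0w^2$.
Apply the sharp G\aa rding inequality on each dyadic range of $R$ and sum. For
some $c>0$ independent of $m$, we obtain
\[
(m\nu_0-4n\ep')\|wb\|^2\leq2\|wb\|\,\|wb'\|+C\|R^{-m-c}b\|^2+C,
\]
where the last norm is taken over a slightly larger region. The coefficient on
the left is positive. Since $b$ is polynomially bounded, we can lower $m$ in
steps of at most $c$ until it equals $m_0+\ep n$.
\end{proof}

Put $\varrho=\int|a|^2\,dy$ and $\varrho_0=\pa_\alpha\beta/X_0^S$. The latter is
comparable to $R^{-\zeta}$, and $X_0\beta=0$ implies $\dv(\varrho_0X_0)=0$. Let
\[
N=(\varrho/\varrho_0)^{1/2}.
\]
Thus $N^2$ is, to leading order, the flux per unit of $\beta$.

\begin{prop}\label{prop:transport}
There is $c>0$ such that, uniformly on $\cU\cap\{R\geq1\}$,
\begin{equation}\label{eq:transport}
N\leq C,\qquad|X_0N|\leq C\big(R^{-c}+\eta(S)\big).
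\end{equation}
\end{prop}

\begin{proof}
Compute $2\re\int\bar a\cdot\cP a\,dy$ from \eqref{eq:P}. The terms $e$,
$\mathsf m$, $Q_2$ and the $y$ components of $X$ drop out. With
$\pa=(\pa_S,\pa_\alpha)$ and norms in $L^2_y$, we find
\begin{align*}
|\dv(\varrho X_0)|&\leq C\varrho^{1/2}\big(\|\cP a\|+\mathcal E\big),\\
\mathcal E&=\sum_{|j|\leq1}\big\||y|^2\pa^ja\big\|+R^{-1/2}\sum_{|j|\leq2}\|\pa^ja\|.
\end{align*}
Therefore $|X_0N|\leq C(\eta+R^{\zeta/2}\mathcal E)+O(R^{-\infty})$.

Let $\ep_1=2(k+1)\ep$. By Proposition~\ref{prop:module} and Sobolev embedding in
$(S,\alpha)$, the function $a$ and its derivatives are $O(R^{-\infty})$ where
$|y|\geq R^{-\gamma+\ep_1}$. Also
$\|\pa^ja\|\leq C_jR^{m_1+(\gamma'+\ep_1/2)|j|}$ for all $j$, with $m_1$ fixed.

Suppose now that $\|a\|\leq CR^m$. Interpolating with these bounds for large
$|j|$, on ranges of $S$ of unit length, gives
$\|\pa^ja\|\leq CR^{m+(\gamma'+\ep_1)|j|}$ for $|j|\leq2$. Hence
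$\mathcal E\leq CR^{m-c}$, where
\[
c=\min\big(2\gamma-\gamma',\ \tfrac12-2\gamma'\big)-3\ep_1 .
\]
We fix $\ep$ so that $c>0$. The backward flow of $X_0$ stays in $\cU$ and
reaches $R=1$. Integrating along it, we may replace $m$ by
$\max(m-c/2,-\zeta/2)$. After finitely many steps $m=-\zeta/2$, and
\eqref{eq:transport} follows.
\end{proof}

\begin{cor}\label{cor:equi}
Let $f_\lambda$ be an admissible family, and write $N=N_\lambda(R,\alpha)$. Then
$N_\infty=\lim_{R\to\infty}N_0(R,0)$ exists, and
$N_\lambda(R,\alpha)\to N_\infty$ as $\lambda\to0$ and $R\to\infty$, uniformly
in $\cU$.
\end{cor}

\begin{proof}
Follow $X_0$ backwards from $(R,\alpha)$ to a point $(R',\alpha')$. By
\eqref{eq:transport}, $N$ changes by $O(R'^{-c})$. This gives the first
assertion. For fixed $R'$ we have $\alpha'\to0$ as $R\to\infty$, since $\beta$ is
conserved. Also, $u_\lambda\to u_0$ locally, with all derivatives, off the
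collision planes. So $N_\lambda(R',\alpha')\to N_0(R',0)$, and we let
$R'\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i) and (iii)]
Consider the integral in (i). Where $\chi_0\neq1$, the function $u_0$ decays
rapidly in $H^{3/2}$ near $\alpha=0$, by Theorem~\ref{thm:prop} and
interpolation. So does its trace on $\{r_1=r_2=s\}$. Thus
Corollary~\ref{cor:equi} gives (i). We choose
$c_Z=\pi^{-1}2^{\zeta/2+1/4}\nu_0\beta_0$, so that
\begin{equation}\label{eq:c}
c(f)=\beta_0N_\infty^2/\pi .
\end{equation}

For (iii), take $\lambda=0$, $R_0=e^{S_0}$ large, and
\[
\tilde a=R_0^{\gamma-\zeta/2}\,\psi(S-S_0,\alpha,R_0^\gamma y)\,Y_\ell(x_1/r_1).
\]
Here $Y_\ell$ is a spherical harmonic, and $\psi\in C_c^\infty$ is radial in its
last argument. We normalize $\psi$ so that the quantity $N$ formed from $\tilde a$
equals $1$ at $(R_0,0)$. Let $\tilde u\in C_c^\infty$ be the function with
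amplitude $\tilde a$. Then $(H-i0)^{-1}H\tilde u=\tilde u$, by
Corollary~\ref{cor:res}.

Split $H\tilde u=f+f'$ by a smooth cutoff in $S-S_0$, so that $f=0$ for
$S\geq S_0+\tau$ and $f'=0$ for $S\leq S_0$. By \eqref{eq:P}, $\cP\tilde a$ has
the same form as $\tilde a$, with a vector valued profile in a bounded subset of
$C_c^\infty$. For fixed $\tau$, both $f$ and $f'$ therefore satisfy the hypotheses
of this section uniformly in $R_0$. Moreover, they tend to $0$ in $\cD$. Indeed,
$\|\jp xf\|^2=O(R_0^{1/2-\zeta})$ with $\zeta>1$, and the other seminorms are
$O(R_0^{-\infty})$ by non-stationary phase in $\log r$.

The solution with source $f'$ thus tends to $0$ locally as $R_0\to\infty$. By
\eqref{eq:transport}, its $N$ tends to $0$ at $(R_0,0)$. So the solution with
source $f$ has $N(R_0,0)=1+o(1)$, and $N_\infty\geq1-C\tau-o(1)$. This $C$ is
independent of $\tau$, because $\eta$ is bounded independently of $\tau$ and its
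coefficient in \eqref{eq:transport} depends only on $Z$. Take $\tau$ small and
then $R_0$ large.
\end{proof}

\section{Outgoing channels}\label{sec:channels}
In this section we rescale only by $L=1/\lambda$. Thus $h=\lambda^{1/2}$ and
$E=1$, and $H$ is unitarily equivalent to $\lambda H_h$. We write $\WF_1$ for the
corresponding wave front set.

\begin{prop}\label{prop:final}
Let $\cO\subset\Real^6$ be a conic Borel set. Let $\Psi$ range over the vectors
in $\Ran1_{[\lambda,\lambda+\delta]}(H)1_\cO(P^+)$ of norm $\delta^{-1/2}$, where
$0<\delta\leq e^{-1/\lambda}$.
\begin{enumerate}
\item $\WF_1(\Psi)$ is disjoint from every escaping trajectory whose final
velocity is not in $\overline\cO$.
\item If $\cO\subset\{p_1\neq0,\ p_2\neq0\}$, then $\WF_1(\Psi)$ is also disjoint
from the captured trajectories and from $\Gamma_\infty$.
\end{enumerate}
\end{prop}

\begin{proof}
By Corollary~\ref{cor:res}(i), the rescaled $\Psi$ is polynomially bounded in
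$H^2_{\mathrm{loc}}$, and $(H_h-1)\Psi=O(h^\infty)$. So $\WF_1(\Psi)$ is invariant
along trajectories, and it suffices to exclude one late point on each.

Recall Kato's theorem \cite[Theorem~XIII.25]{RS}. For a bounded operator $B$, and
on any reducing subspace,
\begin{equation}\label{eq:Kato}
\sup_{\|\psi\|=1}\int_\Real\|Be^{-itH_h/h}\psi\|^2\,dt
=2\pi h\,\sup_I|I|^{-1}\|B1_I(H_h)\|^2 .
\end{equation}
We use the subspace $\mathcal H'=\Ran1_{[1,1+\ep']}(H_h)1_\cO(P^+)$, with $\ep'$
small. For $B=\jp x^{-1}$, both sides of \eqref{eq:Kato} are $O(h^{-C})$.

We prove (ii) first, with the first electron bound. Let $F$ be a smooth
increasing function which is $0$ on $(-\infty,0]$ and $1$ on $[\ep,\infty)$.
Denote unit vectors by hats, and consider the symbol
\[
g(x_2,p_2)=\Big(2-\frac{s_0}{r_2}\Big)F\Big(\frac{r_2}{s_0}-1\Big)
F\Big(\frac{|p_2|}v-1-\frac{\ep s_0}{r_2}\Big)
F\Big(\hat x_2\cdot\hat p_2-\frac12-\frac{\ep s_0}{r_2}\Big).
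\]
Let $\chi(x)$ be a symbol of order $0$, supported in
$\{r_1\leq r_2/2,\ r_2\geq s_0/2\}$ and equal to $1$ on
$\{r_1\leq r_2/4,\ r_2\geq3s_0/4\}$. Put $Q=\chi\,g^w(x_2,hD_{x_2})\,\chi$.

On $\supp\chi$, the function $V+Z/r_1$ agrees with a symbol $\tilde V$ of order
$-1$ in $x_2$, uniformly in the parameter $x_1$. We can arrange
$|\nabla_{x_2}\tilde V|\leq C_0r_2^{-2}$, with $C_0$ depending only on $Z$. Assume
\begin{equation}\label{eq:par}
\ep s_0v^2\geq8C_0,\qquad \tfrac12v^2-10Z/s_0>1+2\ep' .
\end{equation}
Along the Hamilton flow of $\frac12|p_2|^2+\tilde V$, and on $\supp g$, we have
$\dot r_2\geq v/2$. The derivatives of $|p_2|/v$ and $\hat x_2\cdot\hat p_2$ are
at least $-C_0/(vr_2^2)$. So every factor of $g$ increases, and the first one
gives $\dot g\geq c\,r_2^{-2}g$.

The operator $-\frac12h^2\Delta_{x_1}-Z/r_1$ commutes with $g^w$. Where
$\supp\nabla\chi$ meets $\supp g$, the potential is smooth and, by \eqref{eq:par},
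$\frac12|p|^2+V>1+2\ep'$. There $H_h-z$ has a parametrix which is holomorphic for
$z$ near $[1,1+\ep']$. By the Helffer--Sj\"ostrand formula, the terms of $[H_h,Q]$
containing $\nabla\chi$ are then $O(h^\infty)\jp x^{-2}$ as forms on $\mathcal H'$.
The sharp G\aa rding inequality in $x_2$ now gives, on $\mathcal H'$,
\begin{equation}\label{eq:pos}
\tfrac ih[H_h,Q]\geq cB^*B-Ch\tilde B^*\tilde B-O(h^\infty)\jp x^{-2}.
\end{equation}
Here $B=(g/r_2)^w\chi$, and $\tilde B$ is formed in the same way from a symbol of
the same type with slightly larger cutoffs.

Let $\psi(t)=e^{-itH_h/h}\psi$ with $\psi\in\mathcal H'$. As $t\to\pm\infty$ we
have $\jp x^{-1/2}\psi(t)\to0$, so $\liminf\jp{\psi(t),Q\psi(t)}\geq0$. As
$t\to+\infty$ this expectation tends to $0$ by \eqref{eq:free}, since
$\frac12|p|^2>1+2\ep'$ on $\supp g$. Integrating \eqref{eq:pos},
\[
\int\|B\psi(t)\|^2\,dt\leq Ch\int\|\tilde B\psi(t)\|^2\,dt+O(h^\infty)\|\psi\|^2 .
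\]
We iterate this with nested cutoffs, and bound the last integral by
$O(h^{-C})\|\psi\|^2$. It follows that \eqref{eq:Kato} is $O(h^\infty)$ for $B$.
Hence $B\Psi=O(h^\infty)$.

For a captured trajectory with final speed $v_\infty$, choose
$\sqrt2<v<v_\infty/(1+3\ep)$, and then $s_0$ large and $\ep'$ small. Then
\eqref{eq:par} holds, and $B$ is elliptic at all late points. For a point of
$\Gamma_\infty$, choose $s_0=r_2/2$ and $v$ large. Near this point $p_2$ dominates
the lifted momentum, so the lift of $B$ is microlocally an elliptic
pseudodifferential operator in all the variables. This proves (ii).

For (i), let $\omega\in\sphere^5$ be the direction of the final velocity. It lies
on no collision plane. We use the full symbol
\[
g(x,p)=\Big(2-\frac{s_0}r\Big)F\Big(\frac r{s_0}-1\Big)
F\Big(3\ep-|\hat x-\hat p|^2-|\hat p-\omega|^2-\frac{\ep s_0}r\Big)
F_0\big(\tfrac12|p|^2+V\big),
\]
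where $F_0\geq0$ is a cutoff to energies near $1$. For $\ep$ small, $g$ is
supported over a cone in which $V$ is a symbol of order $-1$. Free motion
decreases $|\hat x-\hat p|$ and the force is $O(r^{-2})$. So
$\dot g\geq cr^{-2}g$ if $s_0$ is large. Let $\chi$ be a conic cutoff equal to $1$
near $\supp g$, supported away from $\overline\cO$ and the collision planes. Then
\eqref{eq:pos} holds with $r$ in place of $r_2$. Also $\chi\psi(t)\to0$ as
$t\to+\infty$, by the definition of $P^+$. We conclude as before.
\end{proof}

\section{The threshold law}\label{sec:law}
Let $f=f_\lambda$ be an admissible family, $u=(H-\lambda-i0)^{-1}f$, and
$I=[\lambda,\lambda+\delta]$. Choose $\kappa_1$ so small that the ejection
trajectories with $E=1$ and $|\beta|\leq\beta_0+1$ lie in the interior of $\cU$
while $r\leq9\kappa_1$. Let $\chi=\chi(\lambda r)$ vanish for
$\lambda r\leq\kappa_1$ and equal $1$ for $\lambda r\geq2\kappa_1$. For real
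$\theta\in C_c^\infty(-\beta_0-1,\beta_0+1)$ put
\[
\Theta=\theta(\lambda^{-\zeta}\beta)\chi_0(y),\qquad
\phi=[H,\chi]u,\qquad\phi_\theta=\Theta\phi .
\]

\begin{lemma}\label{lem:flux}
As $\lambda\downarrow0$,
\[
\lim_{\delta\downarrow0}\delta^{-1}\|1_I(H)\phi_\theta\|^2
=\lambda^\zeta\Big(\frac{N_\infty^2}{2\pi}\int\theta^2+o(1)\Big).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:res}, the left side equals
$\pi^{-1}\im\jp{\phi_\theta,(H-\lambda-i0)^{-1}\phi_\theta}$. Let
$\tilde\chi=1-\chi(\lambda r/4)$ and $v=\Theta\chi\tilde\chi u\in C_c^\infty$. Then
\[
(H-\lambda)v=\phi_\theta+\phi'+\phi'',\qquad\phi'=\Theta[H,\tilde\chi]u,\qquad
\phi''=[H,\Theta]\chi\tilde\chi u+\Theta\chi\tilde\chi f .
\]
By Proposition~\ref{prop:transport}, $\|u\|^2=O(\lambda^{\zeta-3/2})$ on the part
of $\cU$ where $\lambda r$ is comparable to $\kappa_1$. Therefore
$\|\phi_\theta\|^2=O(\lambda^{\zeta+3/2})$. The principal symbol of $[H,\Theta]$
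vanishes on $\WF_1(u)$, because $\beta$ is a first integral. Therefore
$\|\phi''\|^2=o(\lambda^{\zeta+3/2})$.

All three vectors have $A$-spectrum in $|A|\leq C\lambda^{-1/2}$, up to errors
which are $O(\lambda^\infty)$ in the domain of every power of $A$. Between such
vectors, \eqref{eq:res} bounds the resolvent by $C\lambda^{-3/2}$. So
$\jp{\phi_\theta,(H-\lambda-i0)^{-1}\phi''}=o(\lambda^\zeta)$. For small
$\kappa_1$, the function $x\cdot p$ is close to $\nu_0r^{1/2}$ on the trajectories
involved. It is thus strictly larger on $\WF_1(\phi')$ than on
$\WF_1(\phi_\theta)$, and \eqref{eq:res} shows that $\phi'$ contributes
$O(\lambda^\infty)$.

It remains to compute
\begin{align*}
\im\jp{\phi_\theta,v}
&=\frac12\int\Theta^2\,\nabla(\chi^2)\cdot\im(\bar u\nabla u)\,dx\\
&=\frac12\int\theta(\lambda^{-\zeta}\beta)^2\,X_0(\chi^2)\,N^2\varrho_0\,dS\,d\alpha
+o(\lambda^\zeta).
\end{align*}
The second equality uses \eqref{eq:zero}. By Corollary~\ref{cor:equi} we may
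replace $N$ by $N_\infty$. In the coordinates $(S,\beta)$, the measure
$X_0(\chi^2)\varrho_0\,dS\,d\alpha$ is $\pa_S(\chi^2)\,dS\,d\beta$. The last line
is therefore $\frac12N_\infty^2\lambda^\zeta\int\theta^2+o(\lambda^\zeta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
Let $\delta\leq e^{-1/\lambda}$, and write $\equiv$ for equality modulo
$O(\lambda^\infty\delta^{1/2})$ in $L^2$. We have
\[
f=\phi+\chi f+(H-\lambda)(1-\chi)u .
\]
So $1_I(H)f\equiv1_I(H)\phi$, by Corollary~\ref{cor:res}.

Let $\mathcal B\subset(-\beta_0,\beta_0)$ be the interval on which
$e_1\leq v_1^2/2\leq e_2$. Its length is $2\beta_0\mu_Z([e_1,e_2])$. Given
$\ep>0$, choose $\theta,\tilde\theta$ with values in $[0,1]$ such that $\theta$ is
supported in the interior of $\mathcal B$, $\int\tilde\theta\leq\ep$, and
$\theta+\tilde\theta=1$ near $\overline{\mathcal B}\cup\{\pm\beta_0\}$.

By Theorem~\ref{thm:prop}, the function $\phi-\phi_\theta-\phi_{\tilde\theta}$ has
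wave front set in $\Gamma_\infty$, on captured trajectories, and on escaping
trajectories with final velocity outside $\overline\cO$. By
Proposition~\ref{prop:final}, this set is disjoint from $\WF_1(\Psi)$. After
rescaling and lifting, the first function is compactly supported and
polynomially bounded in $L^2$, and $\Psi$ is polynomially bounded in
$H^1_{\mathrm{loc}}$. A microlocal partition of unity shows that their pairing is
$O(\lambda^\infty)$. Taking the supremum over $\Psi$,
\[
1_\cO(P^+)1_I(H)(\phi-\phi_\theta-\phi_{\tilde\theta})\equiv0 .
\]
The trajectories through $\WF_1(\phi_\theta)$ have final velocities in the
interior of $\cO$. The same argument, applied to the complement of $\cO$, gives
$(1-1_\cO(P^+))1_I(H)\phi_\theta\equiv0$. Hence
\[
1_\cO(P^+)1_I(H)f\equiv1_I(H)\phi_\theta+1_\cO(P^+)1_I(H)\phi_{\tilde\theta}.
\]
Divide by $(\delta\lambda^\zeta)^{1/2}$ and apply Lemma~\ref{lem:flux} to
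$\theta$ and to $\tilde\theta$. Letting $\delta\to0$, then $\lambda\to0$, and
finally $\ep\to0$, we obtain
\[
\lambda^{-\zeta}\sigma_\cO(\lambda;f_\lambda)\to
\frac{N_\infty^2}{2\pi}\,|\mathcal B|=c(f_0)\,\mu_Z([e_1,e_2]),
\]
by \eqref{eq:c}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:impact}]
This is the usual two-cluster construction, cf.\ \cite{S1,B}. Put
$H^1=-\frac12\Delta_{x_1}-Z/r_1+Z^2/2$. We seek a formal solution
\[
r_2^{-1-i(Z-1)/k_\lambda}e^{-ik_\lambda r_2}\sum_{j\geq0}r_2^{-j}a_j(x_1,\hat x_2),
\qquad a_0=Ye^{-Zr_1}.
\]
Expanding $1/r_{12}$ in multipoles gives
\[
H^1a_j=ik_\lambda(j-1)a_{j-1}+(\text{terms in }a_0,\dots,a_{j-2}).
\]
For $j\geq2$ we choose the $e^{-Zr_1}$ component of $a_{j-1}$ so that the right
side is orthogonal to $e^{-Zr_1}$. The identity
\[
H^1(r_1^nY_\ell e^{-Zr_1})
=\big(Znr_1^{n-1}-\tfrac12(n-\ell)(n+\ell+1)r_1^{n-2}\big)Y_\ell e^{-Zr_1},
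\]
with $Y_\ell=Y_\ell(\hat x_1)$, shows that the equation can then be solved in the
span of these functions with $n\geq\ell$. The construction commutes with
rotations and is smooth in $\lambda\in[0,1]$. Borel summation, followed by a
cutoff to $\{r_1\leq r_2/2,\ r_2\geq1\}$, gives $\tilde u_\lambda$ with
$f_\lambda$ admissible. Now apply Theorem~\ref{thm:main}(ii).
\end{proof}

\appendix
\section{Geometric description of the ejection trajectories}
We prove Proposition~\ref{prop:cl}. The linear analysis is Wannier's \cite{W},
and the passage to scale invariant variables is McGehee's \cite{Mc}.

\subsection*{The limit in the past}
Since $V$ is homogeneous of degree $-1$, we have
$\frac d{dt}(x\cdot p)=\frac12|p|^2+E$. Hence $\nu=r^{-1/2}x\cdot p$ satisfies
\[
\dot\nu=r^{-1/2}\big(\tfrac12|p_\perp|^2+E\big)\geq0,
\]
where $p_\perp$ is the part of $p$ orthogonal to $x$. Pass to the variables
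$(Er,x/r,r^{1/2}p)$, regularized at collisions as in Section~\ref{sec:bichar},
and to the time $d\tau=r^{-1/2}(r_1^{-1}+r_2^{-1})\,dt$. This gives a smooth
autonomous system.

In the past of an ejection trajectory, $Er$ and $\nu$ are bounded. This confines
it to a compact set. Indeed, conservation of energy keeps $r_{12}/r$ away from
$0$. Near $x_1=0$, at $r=1$, it also bounds $|p_q|^2=4r_1|p_1|^2$. Since the total
angular momentum vanishes, $r_2|p_2|\leq\nu+2r_1|p_1|$ is bounded too.

On the backward limit set $\nu$ is constant. So $Er=0$ and $p_\perp=0$ there, and
consequently $\nabla V=bx$ with $b=-V/r^2\geq0$. This equation makes $x_1$ and
$x_2$ collinear. If they lay on the same side, with $r_1<r_2$, we would have
\[
br_1=Z/r_1^2+1/r_{12}^2>Z/r_2^2-1/r_{12}^2=br_2,
\]
which is impossible. On opposite sides we have $Z/r_1^2-br_1=Z/r_2^2-br_2$, so
$r_1=r_2$. The limit set therefore lies in the radial set, which in the present
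variables is a sphere of rest points.

\subsection*{The unstable manifold}
On the radial set $x_1=-x_2=s\omega$ and $\dot s^2=(4Z-1)/(2s)$. A variational
equation $\ddot\eta=Ms^{-3}\eta$ has the solutions $s^{1+\tau}$, where
\[
(1+\tau)(\tau-\tfrac12)=2M/(4Z-1).
\]
For the component of $x_1+x_2$ along $\omega$ we have $M=2Z$, so $\tau=\zeta$ or
$-\frac12-\zeta$. For its transverse components $M=-Z$, which gives (iv). For the
transverse components of $x_1-x_2$ we have $M=\frac14-Z$, so $\tau=0$ or
$-\frac12$; the zero exponents are tangent to the sphere. Finally, $\kappa$ has
exponent $1$.

The sphere is thus normally hyperbolic, with unstable exponents $1$ and $\zeta$.
By \cite{HPS}, every ejection trajectory lies on the two-dimensional unstable
manifold of one of its points. The collinear motions with direction $\omega$ form
an invariant subsystem which contains both unstable directions. So this manifold
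consists of collinear motions, and it is a smooth graph over $(\kappa,\alpha)$.

For fixed $E$ the graph is a flow-invariant surface in a three-dimensional energy
surface, hence Lagrangian. Integrating $p\cdot dx$ from $R=0$ at fixed $\alpha$
gives the primitive $\Phi_0=R^{1/2}\varphi_0(\kappa,\alpha)$. It is even in
$\alpha$ by symmetry. The values in (ii) follow from the exponents. The first
integral is obtained by solving $X_0\log d=\zeta X_0^S-X_0^\alpha/\alpha$. The
right side vanishes at the source $\kappa=\alpha=0$, so it can be integrated
along the backward flow.

\subsection*{Collinear motion}
By symmetry we may assume $\beta\geq0$. The equations are
\[
\ddot r_j=-Z/r_j^2+(r_1+r_2)^{-2},
\]
with reflection at $r_j=0$. Note that $\ddot r_j<0$, since $Z\geq1$. For $\beta>0$,
both $\dot r_2-\dot r_1$ and $r_1\dot r_2-r_2\dot r_1$ are initially positive. They
increase until the first collision, because their derivatives are positive
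multiples of $r_2-r_1$. In particular, $\alpha$ increases until then.

Let $h_j=\frac12\dot r_j^2-Z/r_j$, so that $\dot h_j=\dot r_j(r_1+r_2)^{-2}$. Say
that the trajectory \emph{turns} if $\dot r_1$ vanishes at some time. At the first
such time, which precedes any collision, $\dot r_2>0$ and
\[
h_2-E=Z/r_1-(r_1+r_2)^{-1}>0 .
\]
From then on $r_2$ and $h_2$ increase, and $h_1=E-h_2-(r_1+r_2)^{-1}$ stays below a
negative constant. So $r_1$ is bounded and $\frac12\dot r_2^2$ has a limit greater
than $E$. Moreover,
\[
\dot r_2^2>2Z/r_2,\qquad\dot r_1^2<2Z/r_1-2(r_1+r_2)^{-1},
\]
so $\dot\alpha>0$ whenever $|\alpha|$ is small. Thus a trajectory which has left
$\{|\alpha|\leq\ep_0\}$ never returns to it. Since $r$ increases and
$R\leq r\leq\sqrt2R$, one which has reached $\kappa=2\ep_0$ never returns to
$\{\kappa\leq\ep_0\}$. This completes the proof of (i).

If the trajectory does not turn, then $r_j\to\infty$ and $\dot r_j$ decreases to
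some $v_j\geq0$, with $v_1^2+v_2^2=2E$. Turning is an open condition. So is
$v_1>0$, which is equivalent to having $h_1>0$ at some time before turning. On
the latter set $v_1$ is continuous, since the accelerations are uniformly
$O(t^{-2})$. At $E=1$ and $\beta=0$ we have $v_1=1$. The trajectory with $E=0$ and
$\beta=1$ turns, since otherwise $v_2>v_1\geq0$. By openness and scaling, so do
those with $E=1$ and $\beta$ large.

Finally, compare two trajectories with $E=1$ and $\beta<\beta'$, starting both
clocks at the same small value of $R$. There
$R^{3/2}\pa_\xi^2\Phi_0$ is close to $(1+\zeta)\nu_0$, and
$R^{3/2}\pa_R\pa_\xi\Phi_0$ is close to $0$. So $\delta_1=r_1-r_1'$,
$\del_{}\!\!\!\phantom{.}$\kern0pt$\delta_2=r_2'-r_2$ and their time derivatives are positive initially. Until a
collision occurs, $(\delta_1,\delta_2)$ satisfies a linear second order system.
Its matrix entries are averages of $2Z/r_j^3-2(r_1+r_2)^{-3}$ and of
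$2(r_1+r_2)^{-3}$, and these are positive. Hence $\dot\delta_1$ increases.

It follows that the non-turning trajectories with $\beta\geq0$ form an interval
$[0,\beta_0]$, with $0<\beta_0<\infty$, on which $v_1$ is strictly decreasing. By
openness $v_1(\beta_0)=0$. Since $v_1=\inf_t\dot r_1$ is upper semicontinuous, it
tends to $0$ as $\beta\uparrow\beta_0$. This proves (iii). \qed

\end{document}
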